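\documentclass[12pt]{article}

\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\divi}{div}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Linnik's Theorem for Integers with Missing Digits}
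\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given a set $\mD$ of at least two base-$b$ digits, a positive integer is a \emph{$\mD$-number} if all of its digits lie in $\mD$.
We prove that the least $\mD$-number in an arithmetic progression is bounded by a fixed power of the modulus.
More precisely, every residue class modulo $q$ that contains a $\mD$-number contains one less than $(bq)^{Cb^2\log b}$, where $C$ is an absolute constant.
This answers a question of Konyagin, who obtained the bound $q^{O_b(\log\log q)}$.
(The exponent must depend on $b$, since for $\mD=\{0,1\}$ it is at least $b-1$.)
We also prove the corresponding result for palindromes.
\end{abstract}

\section{Introduction}

Let $\N=\{0,1,2,\ldots\}$, and let $S\subseteq\N$ be a set that meets the residue class $a \bmod q$. How far must one search before finding an element of $S$ in this class? The best-known result of this kind concerns the primes. In 1944 Linnik \cite{Li} proved that if $\gcd(a,q)=1$ and $q\geq2$, then the least prime congruent to $a$ modulo $q$ is at most a fixed power of $q$.

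In this paper, we study the same question for sets defined by their digits. Fix a base $b\geq2$ and a set $\mD\subseteq\{0,1,\ldots,b-1\}$ with $|\mD|\geq2$. We call a positive integer a {\it $\mD$-number} if every digit of its base-$b$ expansion lies in $\mD$, and we write $\mK$ for the set of $\mD$-numbers. For example, take $b=10$ and $\mD=\{0,1\}$. A familiar exercise on the pigeonhole principle shows that every $q\geq1$ has a multiple in $\mK$ with at most $q$ digits. The least such multiples
$$1,10,111,100,10,1110,1001,1000,111111111,10,11,11100,1001,10010,\ldots$$
are listed as \href{https://oeis.org/A004290}{\underline{A004290}} in the {\it On-Line Encyclopedia of Integer Sequences}. We will see that $O(\log q)$ digits are always enough.

Lehmer, Mahler, and van der Poorten \cite{LMP} determined the residue classes that meet $\mK$ when $\mD=\{0,1\}$, and discussed how to find the least element. Now suppose that $0\in\mD$ and $\gcd(\mD)=1$. Erd\H{o}s, Mauduit, and S\'ark\"ozy \cite{EMS} showed that the $\mD$-numbers up to $x$ are equidistributed modulo $q$ if $q$ is coprime to $b(b-1)$ and $q<\exp(c\sqrt{\log x})$. (For a full treatment of fixed moduli coprime to $b$, see \cite{SA}.) Konyagin \cite{Ko} extended the range, and proved that for $q$ coprime to $b$ every class modulo $q$ contains a $\mD$-number of size
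$$ q^{O_b(\log\log q)}. $$
He asked whether $q^{\sigma}$ suffices, for some $\sigma$ independent of $q$, and he showed with the large sieve that it does for almost all $q$. The question is also recorded in Moshchevitin's list of open problems \cite[\S5.6]{Mo}. We know of no later improvement valid for every modulus. Our main result, Theorem~\ref{main} below, gives a positive answer.

The situation for {\it palindromes}, the positive integers whose base-$b$ expansions read the same in both directions, is similar. Improving on Banks, Hart, and Sakata \cite{BHS}, Col \cite{Col} treated individual moduli up to $\exp(c\log x/\log\log x)$. Moduli as large as a power of $x$ have been handled on average \cite{Col,TP}. Theorem~\ref{pal} gives a polynomial bound for the least palindrome in a progression, for every modulus.

Konyagin's question is a problem about subset sums: for $\mD=\{0,1\}$ it asks whether the subset sums of the first $O_b(\log q)$ powers of $b$ cover $\Z/q\Z$. The same double logarithm arises when one covers $\mathbb{F}_p^n$ by the subset sums of a union of bases \cite{ALM}. In that setting it was recently removed by Keevash \cite{Ke}, who showed that $2(p-1)$ bases suffice. For us, however, the exponent of the group is $q$ itself, so the number of bases cannot be allowed to depend on it. Our approach is to look for a lattice point in a cube, and to find it using algebraic geometry.

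\section{Congruence obstructions and a lower bound}
\label{cong}

Let $c_0=\min\mD$, and let $\delta$ be the greatest common divisor of the numbers $c-c_0$ with $c\in\mD$. Given $q\geq2$, write $q=q_1q_2$, where $q_2$ is the largest divisor of $q$ coprime to $b$. Put
$$ t=\lceil\log_2 q\rceil, \qquad \delta_q=\gcd(\delta,q_2),$$
so that $q_1\mid b^t$.

A residue class can fail to meet $\mK$, because a $\mD$-number is determined modulo $q_1$ by its last $t$ digits, and modulo $\delta_q$ by its length. The next lemma says that both of these constraints can be met by a short number.

\begin{lemma}
Let $N\in\mK$ with $N\geq b^t$, and let $n\geq1$. Then there is $N_0\in\mK$, with more than $t+n$ and at most $t+n+b$ digits, such that $N_0\equiv N\pmod{q_1\delta_q}$ and the coefficient of $b^i$ in $N_0$ is $c_0$ for $t\leq i<t+n$.
\label{local}
\end{lemma}

\begin{proof}
A $\mD$-number with $j$ digits is congruent to $c_0(1+b+\cdots+b^{j-1})$ modulo $\delta_q$. The map $x\mapsto bx+1$ permutes $\Z/\delta_q\Z$, so this residue is a purely periodic function of $j$, with period at most $\delta_q<b$. Hence it equals the residue of $N$ for some $j$ with $t+n<j\leq t+n+b$. Let $N_0$ be the $j$-digit number that has the same leading digit and the same last $t$ digits as $N$, and all other digits equal to $c_0$.
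\end{proof}

The following standard example shows that the exponent in Konyagin's question has to grow with $b$.

\begin{proposition}
Let $\mD=\{0,1\}$ and $q=b^j-1$. Then every multiple of $q$ in $\mK$ exceeds $q^{b-1}/b$.
\label{lower}
\end{proposition}

\begin{proof}
Cut a positive multiple of $q$ into blocks of $j$ digits and add the blocks. The result is a positive multiple of $q$ whose digit sum is no larger. Repeating this, we arrive at $q$, which has digit sum $(b-1)j$. So a multiple of $q$ in $\mK$ has at least $(b-1)j$ digits.
\end{proof}

\section{Linnik's theorem for missing digits: outline and tools}

Here are our results. In both, $q\geq2$ and $C$ is an absolute constant.

\begin{theorem}
\label{main}
Let $a$ be an integer.
\begin{enumerate}[(a)]
\item If the class $a\bmod q$ meets $\mK$, or if $\gcd(q,b\delta)=1$, then this class contains an element of $\mK$ less than $(bq)^{Cb^2\log b}$.
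\item If $\mD$ contains $m\geq2$ consecutive digits and $\gcd(q,b)=1$, then the class $a \bmod q$ contains an element of $\mK$ less than $(bq)^{C(b/m)^2}$.
\end{enumerate}
\end{theorem}

\begin{theorem}
Every residue class modulo $q$ that contains a base-$b$ palindrome contains one less than $(bq)^{Cb^2}$.
\label{pal}
\end{theorem}

\begin{remark}
Konyagin's question is the case $c_0=0$, $\delta=1$ of Theorem~\ref{main}(a). If $b\geq4$ and only one digit is missing, then the exponent in part (b) is bounded independently of $b$.
\end{remark}

\begin{proof}[Proof sketch]
Take $\mD=\{0,1\}$ and $\gcd(q,b)=1$. The vectors $x\in\Z^n$ with $\sum x_ib^i\equiv a\pmod q$ form a coset of a lattice $\Lambda$. We want this coset to meet the open cube $(-1,2)^n$, whose integer points are exactly the vectors of zeros and ones.

Lattice points in a polytope correspond to sections of a line bundle on a toric variety. A classical way to produce a section is to construct a sufficiently singular divisor, restrict to a variety of smaller dimension, find a section there, and lift it by a vanishing theorem. We build the divisors from Laurent polynomials whose exponents lie in a large dilate of the cube. Three points need attention:
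\begin{enumerate}[(a)]
\item there may be $n$ restrictions, and their total cost must not grow with $n$;
\item we have no control over the subvarieties that occur;
\item the side of the cube is $3$, so we cannot afford to lose a large constant factor.
\end{enumerate}

For (a), we keep all the polynomials used so far. At each restriction they are sorted by order of vanishing and replaced by their leading terms, which are then used again. This process preserves an upper bound on how fast the spaces of polynomials grow under multiplication. By the Brunn--Minkowski inequality, slow growth forces a large average order of vanishing, and this bounds the total cost of all the steps at once.

For (b), we bound the number of independent monomials on a subvariety using a linear projection of $\Lambda$. The outcome is a criterion, Theorem~\ref{lattice}, that involves only volumes of projections.

For (c), the criterion loses a factor $e=2.718\cdots$, which is less than $3$. The margin is enough to pay for the index of $\Lambda$ in $\Z^n$. Indeed, we divide the digit positions into about $Cb^2$ blocks, each long enough to represent every residue with unrestricted digits. For any given projection, changing the digits of one of these blocks typically moves the projected point very little.
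\end{proof}

\begin{remark}
The scheme of restricting and lifting is that of Shokurov's non-vanishing theorem \cite{Sh}; see \cite[Chap.~3]{KM}. Divisors formed from a whole basis of sections are due to Fujita and Odaka \cite{FO}, and their successive refinement along divisors to Abban and Zhuang \cite{AZ}. The idea of combining averaged vanishing orders with a Brunn--Minkowski inequality for leading exponents appears in the recent proof of Fujita's freeness conjecture \cite{OAI}; see also \cite{Flat} for related work on lattice-free convex bodies. Guo, Fang, and Lu \cite{GFL}, following Smirnov and Vershynin, used slowly varying densities on a cube in their proof of the Koml\'os conjecture. We do not assume any of these results.
\end{remark}

\subsection{Linear systems of slow growth}
\label{systems}

All varieties are irreducible and defined over $\CC$. Let $T=(\CC^*)^n$, with coordinates $z_1,\ldots,z_n$. For a finite set $U\subseteq\Z^n$, let $R_U$ be the span of the monomials $z^u$ with $u\in U$.

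Through Section~\ref{nonvan} we fix a probability distribution $P$ on $\Z^n$ with finite support and rational values. For finite nonempty $U\subseteq\Z^n$, define
$$ g(U)=\sum_{x\in\Z^n}\max_{u\in U}P(x-u).$$
We also fix a smooth projective toric variety $X$ with torus $T$, and a globally generated divisor $H$ supported on $X\setminus T$, such that $z^u\in H^0(X,H)$ whenever $P(u)>0$.

We consider smooth projective varieties $Y$ with a morphism $\varphi:Y\to X$ such that $Y^\circ:=\varphi^{-1}(T)$ is nonempty. The pullbacks of $H$ and $z^u$ to $Y$ are denoted by the same symbols. A {\it divisor over $Y^\circ$} is a prime divisor on a smooth projective birational model $f:Y'\to Y$ that meets $f^{-1}(Y^\circ)$; we identify it with its order of vanishing $v$. If $B$ is a $\Q$-divisor on $Y$, not necessarily effective, write $K_{Y'}+B'=f^*(K_Y+B)$ with $f_*B'=B$. The {\it log discrepancy} $A_B(v)$ is $1$ minus the coefficient of $v$ in $B'$. The pair $(Y,B)$ is {\it log canonical on $Y^\circ$} if $A_B(v)\geq0$ for all $v$ over $Y^\circ$.

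Besides resolution of singularities and basic toric geometry \cite{CLS}, we need three standard facts. We abbreviate ``simple normal crossing'' to snc.
\begin{itemize}
\item[(F1)] If $B$ has snc support and its components meeting $Y^\circ$ have coefficients $<1$ (resp., $\leq1$), then $A_B(v)>0$ (resp., $\geq0$) for all $v$ over $Y^\circ$ \cite[Cor.~2.31]{KM}. In particular, log canonicity can be tested on one log resolution.
\item[(F2)] If $(Y,B)$ is log canonical on $Y^\circ$, and $E$ is a smooth prime divisor with coefficient $1$ in $B$, then $(E,(B-E)|_E)$ is log canonical on $E\cap Y^\circ$. (Apply the adjunction formula and (F1) to the strict transform of $E$ on a log resolution.)
\item[(F3)] If $B$ has snc support and $-(K_Y+B)$ is ample, then $H^1(Y,\lceil-B\rceil)=0$. This is Kawamata--Viehweg vanishing \cite[Thm.~9.1.18]{La}.
\end{itemize}

\begin{definition}
A {\it system} $\mS$ on $Y$ is a finite, possibly empty, list of triples $(a_i,L_i,W_i)$, where $a_i>0$ is rational, $L_i$ is a line bundle, and $W_i$ is a nonzero subspace of $H^0(Y,L_i)$. Its {\it mass} and {\it class} are
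$$ \mu(\mS)=\sum_i a_i\dim W_i, \qquad [\mS]=\sum_i a_i(\dim W_i)L_i .$$
A {\it member} of $\mS$ is a $\Q$-divisor $\sum_i a_i\sum_s\divi(s)$, where $s$ runs through some basis of $W_i$. The system is {\it tame} if
$$ \sum_i a_i\dim(W_iR_U)\leq g(U)\,\mu(\mS)$$
for every finite nonempty $U\subseteq\Z^n$. Here $W_iR_U$ is the span of the products, a space of rational sections of $L_i$.
\end{definition}

Tameness is preserved if we multiply all the weights $a_i$ by a constant, or join two tame systems. The next lemma supplies tame systems on every $Y$.

\begin{lemma}
There is a tame system on $Y$ of mass $1$ and class $H$.
\label{fresh}
\end{lemma}

\begin{proof}
Write $P=\sum_i a_i\mathbf{1}_{V_i}$, where the $a_i$ are positive rationals and the sets $V_i$ are nested. Then
\begin{equation}
\sum_i a_i|V_i|=1,\qquad \sum_i a_i|V_i+U|=g(U).
\label{layers}
\end{equation}
Let $Z=\varphi(Y^\circ)$ and $d=\dim Z$. Renumber the coordinates so that $z_1,\ldots,z_d$ are algebraically independent on $Z$. For $\beta\in\N^{n-d}$, let $\partial^\beta$ be the corresponding monomial in the operators $z_j\,\partial/\partial z_j$ with $j>d$. Order the $\beta$ by total degree and then lexicographically. For a finite-dimensional space $W$ of Laurent polynomials, put
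$$ W^{(\beta)}=\{(\partial^\beta s)|_Z \ : \ s\in W, \text{ and } (\partial^\gamma s)|_Z=0\text{ for all }\gamma<\beta\}.$$

If every $\partial^\beta s$ vanishes on $Z$, then, by Taylor expansion, $s$ vanishes on each fiber of $(z_1,\ldots,z_d)$ that meets $Z$. The union of these fibers is dense in $T$, so $s=0$. Hence $\sum_\beta\dim W^{(\beta)}=\dim W$. Leibniz's rule gives $W^{(\beta)}R_U\subseteq(WR_U)^{(\beta)}$, and so
$$\sum_\beta\dim\bigl(R_{V_i}^{(\beta)}R_U\bigr)\leq\dim (R_{V_i}R_U)=|V_i+U|.$$
Each $\partial^\beta$ maps $R_{V_i}$ to itself, so $R_{V_i}^{(\beta)}$ pulls back injectively to a subspace of $H^0(Y,H)$. By \eqref{layers}, the triples $(a_i,H,R_{V_i}^{(\beta)})$ with $R_{V_i}^{(\beta)}\neq0$ form the required system.
\end{proof}

\subsection{Slow growth forces vanishing}

Let $Q=\{0,1\}^n$. Here and in Section~\ref{nonvan} we assume that $M$ is a positive integer with the following property: for each $d\geq1$ and each surjective homomorphism $\pi:\Z^n\to\Z^d$, there is a finite nonempty $U\subseteq\Z^n$ such that
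\begin{equation}
e(M+1)\bigl(g(U+Q)-1\bigr)\leq d\,|\pi(U)|^{1/d}.
\label{hyp}
\end{equation}

\begin{lemma}
Suppose that $Z=\varphi(Y^\circ)$ has dimension $d\geq1$. Let $\Delta$ be a $\Q$-divisor and $\mS$ a nonempty tame system on $Y$. Then there are a divisor $v$ over $Y^\circ$ and a member $D$ of $\mS$ with
$$A_\Delta(v)=d \qquad\text{and}\qquad v(D)>Md\,\mu(\mS).$$
\label{vanish}
\end{lemma}

\begin{proof}
Again let $z_1,\ldots,z_d$ be algebraically independent on $Z$. Extend the lexicographic monomial valuation of $\CC(z_1,\ldots,z_d)$ to the finite extension $\CC(Z)$. The new value group contains $\Z^d$ with finite index. So the values of the monomials $z^u$ define a homomorphism $\pi$ from $\Z^n$ onto a group isomorphic to $\Z^d$. Choose $U$ as in \eqref{hyp}. Functions with distinct values are linearly independent, and therefore $\dim(R_U|_Z)\geq|\pi(U)|$.

Take a general point $p\in Y^\circ$, outside the support of $\Delta$. The functions $y_j=z_j-z_j(p)$ for $j\leq d$ are local coordinates on $Z$ at $\varphi(p)$. By generic smoothness they extend to local coordinates $(y,y')$ on $Y$ at $p$. Note that every $z^u$ is a power series in $y$ alone. Let $v$ be the order of vanishing along the component of $\{y=0\}$ through $p$. This component has codimension $d$, so $A_\Delta(v)=d$.

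Order the monomials $y^\alpha(y')^\gamma$ first by $|\alpha|=\alpha_1+\cdots+\alpha_d$ and then lexicographically. The {\it leading exponent} of a nonzero power series $s$ is the least $(\alpha,\gamma)$ that occurs in it; thus $v(s)=|\alpha|$. Leading exponents add under multiplication, and a finite-dimensional space has as many leading exponents as its dimension. Trivialize each $L_i$ at $p$, and let $I_{i\gamma}\subseteq\N^d$ be the set of $\alpha$ for which $(\alpha,\gamma)$ is a leading exponent of $W_i$. The leading exponents of $R_U$ on $Y$ form a set $J\times\{0\}$ with $|J|\geq|\pi(U)|$.

The space $R_Q$ contains $y^\alpha$ for all $\alpha\in\{0,1\}^d$. Hence the leading exponents of $W_iR_{U+Q}$ include the disjoint sets $(I_{i\gamma}+J+\{0,1\}^d)\times\{\gamma\}$. For finite nonempty $I\subseteq\N^d$, the Brunn--Minkowski inequality for $I+[0,1]^d$ and $J+[0,1]^d$ gives
$$ |I+J+\{0,1\}^d|\geq\bigl(|I|^{1/d}+|J|^{1/d}\bigr)^d\geq|I|\bigl(1+d\,|J|^{1/d}|I|^{-1/d}\bigr).$$
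Let $I$ be the random set obtained by choosing $I_{i\gamma}$ with probability $a_i|I_{i\gamma}|/\mu(\mS)$. Tameness now yields
$$ d\,|J|^{1/d}\;\EE\,|I|^{-1/d}\leq g(U+Q)-1 .$$
By \eqref{hyp} and Jensen's inequality, it follows that
\begin{equation}
\EE\,|I|^{1/d}\geq e(M+1).
\label{large}
\end{equation}

Finally, fix $I$, and let $d\theta$ be the mean of $\xi_1+\cdots+\xi_d$ over $\xi\in I+[0,1]^d$. Another application of Jensen's inequality shows that
$$ |I|e^{-d}\leq\int_{I+[0,1]^d}e^{-(\xi_1+\cdots+\xi_d)/\theta}\,d\xi\leq\theta^d .$$
So the mean of $|\alpha|$ over $I$, which equals $d(\theta-1/2)$, is at least $d(|I|^{1/d}/e-1/2)$. Choose a basis of each $W_i$ with distinct leading exponents. By \eqref{large}, the resulting member $D$ has $v(D)\geq(M+1/2)\,d\,\mu(\mS)$.
\end{proof}

\subsection{A non-vanishing theorem}
\label{nonvan}

The next result is the inductive core of the proof.

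\begin{proposition}
Let $\Delta$ be a $\Q$-divisor on $Y$ with snc support, and let $\mS$ be a tame system of mass $\mu$. Suppose that
\begin{enumerate}[(i)]
\item the components of $\Delta$ that meet $Y^\circ$ have coefficients less than $1$;
\item $(Y,\Delta+D)$ is log canonical on $Y^\circ$ for every member $D$ of $\mS$;
\item the class $N:=-\bigl(K_Y+\Delta+[\mS]+(1/M-\mu)H\bigr)$ is ample.
\end{enumerate}
Then $H^0(Y,\lceil-\Delta\rceil)\neq0$.
\label{nonvanishing}
\end{proposition}

\begin{proof}
We use induction on $\dim Y$. If $\varphi(Y)$ is a point, then $Y=Y^\circ$, so $\lceil-\Delta\rceil$ is effective by (i) and we are done. Assume from now on that $\dim\varphi(Y)\geq1$.

\medskip

\noindent {\it Step 1: enlarging the system.} Let $\mS_0$ be the system of Lemma~\ref{fresh}. For members $D$ of $\mS$ and $D_0$ of $\mS_0$, consider the supremum of the $\tau\geq0$ such that $(Y,\Delta+D+\tau D_0)$ is log canonical on $Y^\circ$. If finite, it is rational and is attained at a divisor on a log resolution. By Lemma~\ref{vanish}, it is finite for some $D_0$.

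These suprema take only finitely many values. Indeed, the choices of bases are parametrized by a variety. Over a dense open subset of any subvariety of the parameter space, a log resolution of the whole family restricts to log resolutions of the fibers, with the same coefficients, by generic smoothness. The claim follows by Noetherian induction.

Let $\tau$ be the least value. If $\tau>0$, join $\mS_0$ to $\mS$ with its weights multiplied by $\tau$. This preserves tameness and (ii), and does not change $N$. So we may assume that
$$ v(D)=A_\Delta(v)$$
for some member $D$ of $\mS$ and some $v$ over $Y^\circ$. In particular, $\mS$ is nonempty by (F1). Lemma~\ref{vanish} and (ii) then give
\begin{equation}
\mu<1/M.
\label{mass}
\end{equation}

\medskip

\noindent {\it Step 2: choosing a divisor $E$.} Let $\mathcal{B}_i$ be the bases that define $D$. Take a projective log resolution $f:Y'\to Y$ on which $v$ is a divisor and the base ideal of every nonempty subset of every $\mathcal{B}_i$ becomes invertible. Let $\Sigma$ be the snc divisor formed by the exceptional locus and the preimages of the supports of $\Delta$ and $D$. Write $K_{Y'}+\Delta'=f^*(K_Y+\Delta)$.

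Call a component of $\Sigma$ {\it inner} if it meets $f^{-1}(Y^\circ)$. An inner component has coefficient $<1$ in $\Delta'$ and coefficient $\leq1$ in $\Delta'+f^*D$. Call it {\it critical} if the latter coefficient is $1$. By Step 1 there is a critical component, and every critical component has positive coefficient in $f^*D$.

There is an effective exceptional $\Q$-divisor $\Theta$ such that $f^*N-\Theta$ is ample \cite[Lemma~2.62]{KM}. Ampleness is an open condition, so we may perturb $\Theta$ until its support is $\Sigma$ and the ratios $\ord_E(f^*D)/\ord_E(\Theta)$, for critical $E$, are distinct. Let $E$ be the critical component with the least ratio, and call this ratio $\kappa$. Put $E^\circ=E\cap f^{-1}(Y^\circ)$.

\medskip

\noindent {\it Step 3: restricting the system to $E$.} Let $F_{ij}=\{s\in W_i:\ord_E(s)\geq j\}$. For every basis of $W_i$, the sum of the orders along $E$ is at most $\sum_{j\geq1}\dim F_{ij}$. Equality holds exactly when the basis contains a basis of each $F_{ij}$, and such bases exist. Since $E$ is critical, (ii) shows that $D$ has the largest order along $E$ among all members. Therefore each $F_{ij}$ is spanned by a subset of $\mathcal{B}_i$.

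Consider the pairs $(i,j)$ with $F_{ij}\neq F_{i,j+1}$. Let $\Phi_{ij}$ be the fixed divisor of $F_{ij}$ on $Y'$. Its coefficient along $E$ is $j$, and $L_{ij}:=f^*L_i-\Phi_{ij}$ is globally generated. Dividing by $\Phi_{ij}$ and restricting to $E$ identifies $F_{ij}/F_{i,j+1}$ with a subspace $W_{ij}\subseteq H^0(E,L_{ij}|_E)$. The triples $(a_i,L_{ij}|_E,W_{ij})$ form a system $\mS_E$ on $E$ of mass $\mu$.

This system is tame. To see this, note that the elements of $R_U$ are regular at the generic point of $E$. So $W_{ij}R_U$ embeds in the $j$'th graded piece of $W_iR_U$ for the filtration by $\ord_E$. Hence $\sum_j\dim(W_{ij}R_U)\leq\dim(W_iR_U)$.

Define
$$ \Phi=\sum_{i,j}a_i(\dim W_{ij})\Phi_{ij},\qquad L=\sum_{i,j}a_i(\dim W_{ij})L_{ij}.$$
Then $L$ is nef, the class of $\Phi+L$ is $f^*[\mS]$, and $[\mS_E]=L|_E$. Moreover $0\leq\Phi\leq f^*D$, and these two divisors have the same coefficient along $E$.

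Let $D_E$ be any member of $\mS_E$. Lifting the chosen bases of the $W_{ij}$ to the $F_{ij}$, we obtain bases of the $W_i$, and hence a member $D_1$ of $\mS$. We have $f^*D_1=\Phi+D_2$, where $D_2$ is effective, does not contain $E$, and restricts to $D_E$. By (ii) and (F2),
\begin{equation}
\bigl(E,\ (\Delta'+\Phi-E)|_E+D_E\bigr)\text{ is log canonical on }E^\circ .
\label{adj}
\end{equation}

\medskip

\noindent {\it Step 4: perturbing.} Put $\Psi=(1-\eta)\Phi+\eta\kappa\Theta$, where $\eta\in(0,1)$ is rational. The coefficient of $E$ in $\Delta'+\Psi$ is $1$. Every other critical component has coefficient $<1$, by the choice of $\kappa$. Fix $\eta$ so small that the remaining inner components also have coefficients $<1$. For rational $\varepsilon\in(0,1)$, set
$$ \Gamma=\Delta'+(1-\varepsilon)\Phi+\varepsilon\Psi,\qquad \Delta_E=(\Gamma-E)|_E .$$
Then $\Gamma\geq\Delta'$, the coefficient of $E$ in $\Gamma$ is $1$, and all other inner coefficients are $<1$.

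We claim that $\Delta_E$, together with the system $\mS_E$ with its weights multiplied by $1-\varepsilon$, satisfies (i)--(iii) on $E$ when $\varepsilon$ is small. Since $\Sigma$ is snc, $\Delta_E$ has snc support and satisfies (i). For (ii), observe that
$$\Delta_E+(1-\varepsilon)D_E=(1-\varepsilon)\bigl((\Delta'+\Phi-E)|_E+D_E\bigr)+\varepsilon(\Delta'+\Psi-E)|_E .$$
This is a convex combination of two divisors that are log canonical on $E^\circ$, by \eqref{adj} and (F1). By adjunction, the class in (iii) is the restriction to $E$ of
\begin{align*}
N'&:=-\bigl(K_{Y'}+\Gamma+(1-\varepsilon)L+(1/M-(1-\varepsilon)\mu)H\bigr)\\
&=f^*N+\varepsilon\bigl(f^*[\mS]-\Psi-\mu H\bigr)\\
&=f^*\bigl((1-\varepsilon\eta\kappa)N+\varepsilon\eta[\mS]-\varepsilon\mu H\bigr)+\varepsilon(1-\eta)L+\varepsilon\eta\kappa\,(f^*N-\Theta).
\end{align*}
For small $\varepsilon$, the first term in the last line is the pullback of an ample class. The second term is nef and the third is ample. So $N'$ is ample, and the claim is proved. By induction, $H^0(E,\lceil-\Delta_E\rceil)\neq0$.

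\medskip

\noindent {\it Step 5: lifting a section.} By \eqref{mass}, the class
$$-(K_{Y'}+\Gamma)=N'+(1-\varepsilon)L+(1/M-(1-\varepsilon)\mu)H$$
is ample. So $H^1(Y',\lceil-\Gamma\rceil)=0$ by (F3). Since $\Sigma$ is snc, we have an exact sequence
$$0\to\mathcal{O}_{Y'}(\lceil-\Gamma\rceil)\to\mathcal{O}_{Y'}(\lceil-\Gamma\rceil+E)\to\mathcal{O}_E(\lceil-\Delta_E\rceil)\to0,$$
and it follows that $\lceil-\Gamma\rceil+E$ has a nonzero section. Now $\lceil-\Gamma\rceil+E\leq\lceil-\Delta'\rceil$. Away from $E$ this holds because $\Gamma\geq\Delta'$, and along $E$ because the coefficient of $E$ in $\Delta'$ is less than $1$. Pushing forward to $Y$, we get a nonzero section of $\lceil-\Delta\rceil$.
\end{proof}

\subsection{Lattice points in convex sets}

Let $\rho$ be a smooth, compactly supported probability density on $\R^n$. For compact nonempty $B\subseteq\R^n$, define
$$ w(B)=\int_{\R^n}\max_{u\in B}\,\langle-u,\nabla\rho(x)\rangle\,dx .$$
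This function is monotone in $B$, and it satisfies $w(B+B')=w(B)+w(B')$ and $w(rB)=rw(B)$ for $r>0$. It does not change if $\rho$ is translated.

\begin{theorem}
Let $\Lambda\subseteq\R^n$ be a lattice, and let $\Omega$ be an open convex set containing the support of $\rho$. Suppose that for each $d\geq1$ and each linear map $\pi:\R^n\to\R^d$ with $\pi(\Lambda)=\Z^d$, there is a compact convex $B\subseteq\R^n$ such that
$$ e\,w(B)<d\,\vol(\pi(B))^{1/d}.$$
Then $\Omega$ contains a point of $\Lambda$.
\label{lattice}
\end{theorem}

\begin{proof}
After a linear change of variables we may assume $\Lambda=\Z^n$. First we find a {\it finite} list of finite sets $U\subseteq\Z^n$ such that each $\pi$ satisfies
\begin{equation}
e\,w(U+Q)<d\,|\pi(U)|^{1/d}
\label{discrete}
\end{equation}
for some $U$ in the list.

Choose a positive integer $r$ with $r^{1/n}>e\,w([0,1]^n)$, and let $U_0=\{0,\ldots,r-1\}^n$. Suppose that the span of $(U_0-U_0)\cap\ker\pi$ is smaller than $\ker\pi$. Then it meets some coordinate subspace of dimension $d+1$ only at $0$, and $\pi$ is injective on the part of $U_0$ in that subspace. Hence $|\pi(U_0)|^{1/d}\geq r^{1+1/n}$. Since $w(U_0+Q)\leq r\,w([0,1]^n)$, the set $U_0$ satisfies \eqref{discrete}.

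This leaves finitely many kernels, and \eqref{discrete} depends on $\pi$ only through its kernel. Fix one such $\pi$, and take $B$ as in the hypothesis. Let $F$ be a closed fundamental parallelepiped of the lattice $\Z^n\cap\ker\pi$ in $\ker\pi$. For $\lambda>0$ put $U=\Z^n\cap(\lambda B+F)$. Then $\pi(U)$ contains $\Z^d\cap\lambda\pi(B)$. So, as $\lambda\to\infty$,
$$|\pi(U)|\geq(1+o(1))\lambda^d\vol(\pi(B)),\qquad w(U+Q)\leq\lambda w(B)+O(1).$$
Thus \eqref{discrete} holds for large $\lambda$, and the list is complete.

Choose a rational polytope $\Pi\subseteq\Omega$ containing the support of $\rho$. Let $M$ be a large integer such that $M\Pi$ has integer vertices, and let $P$ be the probability distribution on $\Z^n$ proportional to $\rho(x/M)$. For fixed $U$, Taylor's formula and the convergence of Riemann sums give
$$ M\bigl(g(U)-1\bigr)=\frac{\sum_x\max_{u\in U}M\bigl(\rho((x-u)/M)-\rho(x/M)\bigr)}{\sum_x\rho(x/M)}\longrightarrow w(U)\qquad(M\to\infty).$$
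As our list is finite, we can fix $M$ so that \eqref{hyp} holds for every $\pi$, with strict inequality and with $U$ in the list. Only finitely many inequalities are involved, so we may perturb $P$, keeping its support, to make its values rational.

Let $X$ be a smooth projective toric variety whose fan refines the normal fan of $\Pi$, and let $H$ be the globally generated invariant divisor with polytope $M\Pi$. Let $H_1$ be an ample invariant divisor, with polytope $\Pi_1$. Choose a rational $\varepsilon>0$ such that $\Pi+\varepsilon\Pi_1\subseteq\Omega$. The reduced boundary $\partial X=X\setminus T$ is an snc divisor of class $-K_X$. Apply Proposition~\ref{nonvanishing} with $Y=X$, the empty system, and
$$\Delta=\partial X-H/M-\varepsilon H_1.$$
Conditions (i) and (ii) hold because $\Delta$ does not meet $T$, and the class in (iii) is $\varepsilon H_1$. So the invariant divisor $\lceil-\Delta\rceil$ has a nonzero section, and hence a monomial section $z^u$. Since $\lceil-\Delta\rceil\leq H/M+\varepsilon H_1$, the lattice point $u$ lies in the polytope of the latter divisor, which is $\Pi+\varepsilon\Pi_1$.
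\end{proof}

\subsection{Covering a finite abelian group}

Let $G$ be a finite abelian group, let $h:\Z^n\to G$ be a homomorphism, and let $s>0$. We call a set $I\subseteq\{1,\ldots,n\}$ an {\it $s$-block} if there is a random vector $x\in\Z^n$, taking finitely many values and supported on $I$, such that
\begin{itemize}
\item $\Var\langle x,u\rangle\leq s^2|u|^2$ for all $u\in\R^n$, where $|u|$ is the Euclidean norm; and
\item $h(x)$ is within total variation distance $1/100$ of the uniform distribution on $G$.
\end{itemize}

\begin{proposition}
There is an absolute constant $C_0\geq 1$ with the following property. If $m\geq2$ is an integer and there are $k\geq C_0s^2/m^2$ pairwise disjoint $s$-blocks, then $h(\{0,1,\ldots,m-1\}^n)=G$.
\label{cover}
\end{proposition}

\begin{proof}
The image of $h$ is a subgroup with at least $0.99|G|$ elements, so $h$ is onto. Let $\Lambda=\ker h$. It suffices to show that every translate of $(-1,m)^n$ meets $\Lambda$. As $w$ is unaffected by translating $\rho$, we need only verify the hypothesis of Theorem~\ref{lattice} for one density on this cube.

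Since $0.34>1/3$, there is a smooth even function $\psi\geq0$, compactly supported in $(-3/2,3/2)$ and nonincreasing on $[0,\infty)$, with $\int\psi^2=1$ and $\psi(0)^2\leq0.34$. Fix it once and for all, and put $J_0=4\int(\psi')^2$. Let $\lambda=3/(m+1)\leq1$, and define
$$\rho=\chi^2,\qquad \chi(x)=\prod_{1\leq i\leq n}\sqrt{\lambda}\;\psi\!\left(\lambda\Bigl(x_i-\frac{m-1}2\Bigr)\right).$$
For the segment joining $0$ to a unit coordinate vector $\be_i$, we have
\begin{equation}
w([0,\be_i])=\lambda\psi(0)^2\leq0.34.
\label{segment}
\end{equation}

Let $\pi$ be given, with $\pi(\Lambda)=\Z^d$, and let $p$ be the orthogonal projection onto the $d$-dimensional space $(\ker\pi)^\perp$. Choose $d$ of the vectors $\be_i$ whose images under $\pi$ are independent, and let $B_1$ be the sum of the corresponding segments $[0,\be_i]$. Let $B_2$ be the closed ball about $0$ in $(\ker\pi)^\perp$ of radius $r=10s\sqrt{d/k}$. We take $B=B_1+B_2$.

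First we bound $w(B)$ from above. The integral $\int\partial_i\chi\,\partial_j\chi$ equals $\lambda^2J_0/4$ if $i=j$, and $0$ otherwise. By the Cauchy--Schwarz inequality,
$$ w(B_2)=2r\int\chi\,|p\nabla\chi|\leq r\lambda\sqrt{J_0d}\leq\frac{30\,s\sqrt{J_0}}{m\sqrt k}\,d .$$
This is at most $d/100$ if $C_0\geq9\cdot10^6J_0$. With \eqref{segment}, we get $w(B)\leq0.35d$.

Next we bound $\vol(\pi(B))$ from below. Let $u_1,\ldots,u_d$ be an orthonormal basis of $(\ker\pi)^\perp$. The random vector $x$ belonging to a block $I$ satisfies
$$\EE\,|p(x-\EE x)|^2=\sum_{j}\Var\langle x,u_j\rangle\leq s^2\sum_j\sum_{i\in I}\langle\be_i,u_j\rangle^2 .$$
Summed over the $k$ disjoint blocks, the right-hand side is at most $s^2d$. So for some block it is at most $s^2d/k$. For this block, Markov's inequality shows that $p(x-\EE x)\in B_2$ with probability at least $0.99$. Let $V$ be the set of values of $x$ for which this happens. Then
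$$ |h(V)|\geq0.98|G|\qquad\text{and}\qquad\pi(V)-\pi(\EE x)\subseteq\pi(B_2).$$

Let $\nu$ be the index of $\Z^d$ in the lattice $\Lambda'=\pi(\Z^n)$. The group $\Lambda'/\Z^d$ is a quotient of $G=\Z^n/\Lambda$, so $|\pi(V)|\geq0.98\nu$. The parallelepiped $\pi(B_1)$ is spanned by independent vectors of $\Lambda'$. It therefore contains a measurable fundamental domain for $\Lambda'$, which has volume $1/\nu$. The translates of this domain by the points of $\pi(V)-\pi(\EE x)$ are disjoint and lie in $\pi(B)$. Hence $\vol(\pi(B))\geq0.98$, and
$$ e\,w(B)\leq0.35ed<0.98d\leq d\,\vol(\pi(B))^{1/d},$$
as required.
\end{proof}

\section{The complete proof}

It remains to find blocks among the digit positions. We keep the notation $c_0$, $\delta$, $q_1$, $q_2$, $\delta_q$, and $t$ of Section~\ref{cong}, and we put
$$\ell=\lceil\log_bq\rceil+8 .$$
If $y_0,\ldots,y_{\ell-1}$ are independent and uniform on $\{0,\ldots,b-1\}$, then each has variance less than $b^2/12$, and $\sum_j y_jb^j$ is uniform on $\{0,\ldots,b^\ell-1\}$. Its residue modulo $q_2$ is within total variation distance $q_2/b^\ell\leq b^{-8}$ of uniform.

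\begin{proof}[Proof of Theorem~\ref{main}]
(a) Choose $c_1,\ldots,c_r\in\mD$ such that the numbers $c_j-c_0$ have greatest common divisor $\delta$. We can take $r\leq1+\log_2b$, because adjoining a digit that lowers the greatest common divisor at least halves it. Let $k=\lceil C_0b^2\rceil$ and $n=kr\ell$.

Suppose that the class of $a$ contains $N\in\mK$. If $N<b^t$, then $N$ is already small enough. Otherwise take $N_0$ from Lemma~\ref{local}. If instead $\gcd(q,b\delta)=1$, then $q_1\delta_q=1$, and we apply the lemma to any large element of $\mK$. In both cases $N_0\equiv a\pmod{q_1\delta_q}$.

Divide the positions $t\leq i<t+n$ into $k$ groups, each made up of $r$ runs of $\ell$ consecutive positions. If $i$ lies in the $j$'th run of its group, put $v_i=(c_j-c_0)b^i$. Let $G$ be the subgroup of $\Z/q_2\Z$ generated by $\delta$, and define $h:\Z^n\to G$ by $h(x)=\sum_i x_iv_i$.

Each group is a $b$-block. Indeed, let its coordinates be independent and uniform on $\{0,\ldots,b-1\}$. Since $b$ is invertible modulo $q_2$, the contribution of the $j$'th run is within $b^{-8}$ of uniform on the subgroup generated by $c_j-c_0$. These contributions are independent and the subgroups have sum $G$. So $h(x)$ is within $rb^{-8}\leq b^{-7}<1/100$ of uniform on $G$.

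Since $\delta_q$ divides $a-N_0$, the residue of $a-N_0$ modulo $q_2$ lies in $G$. By Proposition~\ref{cover} with $m=2$, there are $x_i\in\{0,1\}$ such that
$$ N_1:=N_0+\sum_ix_iv_i\equiv a\pmod{q_2}.$$
Every $v_i$ is divisible by $b^t$, so the congruence also holds modulo $q_1$. Adding $v_i$ changes one digit from $c_0$ to $c_j$, so $N_1\in\mK$. Finally, $N_1$ has at most $t+n+b=O\bigl(b^2(\log b)(1+\log_bq)\bigr)$ digits, which gives the stated bound.

\medskip

\noindent (b) Suppose that $c,c+1,\ldots,c+m-1\in\mD$. Let $k=\lceil C_0b^2/m^2\rceil$ and $n=k\ell$, and let $N_0$ consist of the digit $c+1$ followed by $n$ copies of the digit $c$. Define $h:\Z^n\to\Z/q\Z$ by $h(x)=\sum_{0\leq i<n}x_ib^i$. Any $\ell$ consecutive positions form a $b$-block. By Proposition~\ref{cover}, we have $N_0+\sum_i x_ib^i\equiv a\pmod q$ for some $x_i\in\{0,\ldots,m-1\}$. The left-hand side is a $\mD$-number with $n+1=O\bigl((b/m)^2(1+\log_bq)\bigr)$ digits.
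\end{proof}

\begin{proof}[Proof of Theorem~\ref{pal}]
Let $N$ be a palindrome in the given class. Put $k=\lceil C_0b^2\rceil$ and $n=k(\ell+1)$. Since $t+n=O(b^2(1+\log_bq))$, it is enough to find a palindrome in the class with at most $2(t+n)+3$ digits. We may assume that $N$ is longer than this.

Choose $L$ congruent to the length of $N$ modulo $4$, with $2(t+n)\leq L\leq2(t+n)+3$. Let $N_0$ be the $L$-digit palindrome that has the same first $t$ and last $t$ digits as $N$, the same middle digit if $L$ is odd, and zeros elsewhere. Then $N_0\equiv N\pmod{q_1}$. The numbers $v_i=b^i+b^{L-1-i}$ satisfy
\begin{equation}
v_i\equiv b^iv_0\pmod{b^2-1},\qquad bv_{i+1}-v_i=(b^2-1)b^i .
\label{pairs}
\end{equation}

Let $G$ be the subgroup of $\Z/q_2\Z$ generated by $v_0$ and $b^2-1$, and let $G'$ be the subgroup generated by $b^2-1$. Modulo $b^2-1$, each symmetric pair of digits of $N$ or $N_0$ contributes a multiple of $v_0$, and the two middle digits, if present, contribute equally. Hence $N-N_0$ lies in $G$. By \eqref{pairs}, each $v_i$ generates $G/G'$, a group whose order divides $b^2-1$.

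Define $h:\Z^n\to G$ by $h(x)=\sum_{t\leq i<t+n}x_iv_i$, and divide these positions into $k$ runs of length $\ell+1$. For the run starting at $i$, put
$$ x=y\,\be_i+\sum_{0\leq j<\ell}y_j\,(b\,\be_{i+j+1}-\be_{i+j}),$$
where $y$ is uniform on $\{0,\ldots,b^2-2\}$, the $y_j$ are uniform digits, and all are independent. By \eqref{pairs},
$$h(x)=yv_i+(b^2-1)b^i\sum_jy_jb^j .$$
The first term is uniform modulo $G'$, and the second is within $b^{-8}$ of uniform on $G'$. So $h(x)$ is within $b^{-8}$ of uniform on $G$. Also
$$\Var\langle x,u\rangle\leq\frac{b^4+b^2(b+1)^2}{12}\,|u|^2\leq b^4|u|^2 .$$
Thus each run is a $b^2$-block. Proposition~\ref{cover} with $m=b$ gives digits $x_i$ such that $N_0+\sum_ix_iv_i\equiv N\pmod{q_2}$. The left-hand side is an $L$-digit palindrome. It is also congruent to $N$ modulo $q_1$, because each $v_i$ in the sum is divisible by $b^t$.
\end{proof}

\section{Final remarks}

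The positions that we vary in the proof of Theorem~\ref{main}(b) need not be the last ones, because $b$ is invertible modulo $q$. So any $\mD$-number that is long enough can be moved into any class modulo $q$ by changing its digits only in a prescribed interval of $O((b/m)^2(1+\log_bq))$ positions. On the other hand, the method proves existence only. It gives no asymptotic formula, and no way to find the digits in time polynomial in $\log q$.

For $\mD=\{0,1\}$, let $\sigma(b)$ be the infimum of the exponents $\sigma$ such that, for all large $q$ coprime to $b$, every class modulo $q$ contains a $\mD$-number less than $q^\sigma$. Proposition~\ref{lower} and Theorem~\ref{main}(b) show that
$$ b-1\leq\sigma(b)\leq Cb^2 .$$
We have not determined the true order of growth. The square comes from the product density in Proposition~\ref{cover}, with which $k$ blocks gain only a factor $\sqrt k$. We expect the lower bound to be closer to the truth.

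\begin{conjecture}
We have $\sigma(b)=O(b)$.
\end{conjecture}

\end{document}
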